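\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\bP{\mathbb{P}}
\def\bC{\mathbb{C}}
\def\bH{\mathbb{H}}
\def\cO{\mathcal{O}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\coker{\mathrm{coker}}
\def\Cliff{\mathrm{Cliff}}
\def\gon{\mathrm{gon}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Syz{\mathrm{Syz}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[A converse to L'vovski's theorem]{A converse to L'vovski's theorem, and singular curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a nonsingular curve, embedded without trisecant lines by a complete linear system $|L|$, and assume that $\Cliff(C)$ is large compared with $\Cliff(L)$. We prove that $C$ is a hyperplane section of a surface other than a cone if and only if the Gaussian map $\Phi_{L,\omega_C}$ is not surjective. We prove the same criterion for canonical curves with any number of nodes and cusps whose normalization has genus $\ge 11$ and Clifford index $\ge 3$. This extends the theorem of Wahl and Arbarello--Bruno--Sernesi on nonsingular canonical curves. The proofs use the quadrics that are singular at a point of the curve, and a generalization of Green's theorem on quadrics of rank four.
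\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be an integral projective curve which is a local complete intersection, embedded in $\bP^r$ by the complete linear system of a very ample sheaf $L$. The rule $\sum s_i\otimes t_i\mapsto \sum t_i\,ds_i$ defines the \emph{Gaussian map}
$$
\Phi_{L,\omega_\Gamma}:\ker\left[H^0(L)\otimes H^0(\omega_\Gamma)\to H^0(L\omega_\Gamma)\right]\longrightarrow H^0(\Omega^1_\Gamma\otimes L\omega_\Gamma).
$$
For $L=\omega_\Gamma$ its image is that of the \emph{Wahl map}
$$
\Phi_{\omega_\Gamma}:{\textstyle\bigwedge^2}H^0(\omega_\Gamma)\longrightarrow H^0(\Omega^1_\Gamma\otimes\omega_\Gamma^2).
$$
An \emph{extension} of $\Gamma$ is an integral surface $X\subset\bP^{r+1}$ such that $X\cap\bP^r=\Gamma$ as schemes. The curve is \emph{extendable} if it has an extension which is not a cone. The basic obstruction was found by Wahl \cite{W87} for curves on K3 surfaces, and by Zak and L'vovski in general (see \cite{Lv} and the survey \cite{Lo}):

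\begin{thm}[Wahl, Zak, L'vovski]\label{lvovski}
Let $C\subset \bP^r$, $r\ge3$, be a nonsingular curve of positive genus embedded by $|L|$. If $C$ is extendable then $\Phi_{L,\omega_C}$ is not surjective.
\end{thm}

The central question is whether this obstruction is the only one. Some hypothesis is needed, as elliptic normal curves of degree $\ge10$ show. For canonical curves Wahl \cite{W97} reduced the question to a vanishing statement, which was later proved in \cite{ABS}. Another proof of Wahl's reduction is given in \cite{ABL}.

\begin{thm}[Wahl, Arbarello--Bruno--Sernesi]\label{abs}
Let $C\subset\bP^{g-1}$ be a nonsingular canonical curve with $g\ge11$ and $\Cliff(C)\ge3$. Then $H^1(\cI_C^2(k))=0$ for $k\ge3$, and $C$ is extendable if and only if $\Phi_{\omega_C}$ is not surjective.
\end{thm}

Ciliberto, Dedieu and Sernesi \cite{CDS} showed that such a curve even has a \emph{universal extension}. For $\Gamma\subset\bP^r$ as above, with $n$ the corank of $\Phi_{L,\omega_\Gamma}$, this means an arithmetically Cohen--Macaulay (ACM) variety $Y\subset\bP^{r+n}$ of dimension $n+1$, with $Y\cap\bP^r=\Gamma$, such that:
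\begin{itemize}
\item for every linear space $\Lambda\supset\bP^r$ of dimension $r+1$, the surface $Y\cap\Lambda$ is an extension of $\Gamma$ and is not a cone;
\item up to projectivities fixing $\bP^r$ pointwise, every extension which is not a cone arises from exactly one $\Lambda$.
\end{itemize}
Ciliberto and Dedieu \cite{CD} constructed universal extensions for pluricanonical curves, and for certain embeddings of hyperelliptic and genus $3$ curves, by classifying the surfaces involved.

Singular curves on K3 surfaces lead outside these cases. A Wahl-type obstruction for them was asked for in \cite{FKPS}. The Wahl map of the normalization does not provide one \cite{Se}. Kemeny \cite{Ke} proposed twisting by the divisor over the nodes, and the following is known:

\begin{thm}[Fontanari--Sernesi \cite{FS}]\label{fs}
Let $\Gamma$ be an integral curve of arithmetic genus $\ge9$ whose class generates the Picard group of a K3 surface. Assume that its only singularity is a node or an ordinary cusp, and let $T$ be the degree two divisor over it on the normalization $C$. Then $\Phi_{\omega_C(-T),\omega_C}$ is not surjective, and neither is the Gaussian map $\bigwedge^2H^0(\omega_C(-T))\to H^0(\omega_C^3(-2T))$.
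\end{thm}

This is a necessary condition, obtained by applying Theorem \ref{lvovski} to $\omega_C(-T)$. We prove two theorems in the opposite direction. Recall that $\Cliff(L)=\deg L-2h^0(L)+2$.

\begin{thm}\label{main}
Let $C$ be a nonsingular curve of genus $g$ and $c\ge0$ an integer such that
\begin{equation}\label{H}
\Cliff(C)\ge 2c+10,\qquad\text{or}\qquad \Cliff(C)\ge c+6\ \text{ and }\ g>9(c+4)^2.
\end{equation}
Let $L$ be a very ample sheaf with $\Cliff(L)\le c$ which embeds $C$ without trisecant lines. Then $C$ has a universal extension. In particular, $C$ is extendable if and only if $\Phi_{L,\omega_C}$ is not surjective.
\end{thm}

Under \eqref{H} the theorem applies to $L=\omega_C(-T)$ for every effective divisor $T$ of degree $\le c$, to Prym-canonical embeddings when $c=2$, and to every embedding of degree $\ge2g-c$ without trisecants. Neither $C$ nor $L$ is assumed to be general.

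The second theorem characterizes the singular curves themselves. It places no bound on the number of singular points.

\begin{thm}\label{singular}
Let $\Gamma$ be an integral curve whose singularities are nodes and ordinary cusps. Assume that its normalization has genus $\ge11$ and Clifford index $\ge3$, and embed $\Gamma$ by $|\omega_\Gamma|$.
\begin{enumerate}
\item[(i)] $\Gamma$ has a universal extension. In particular, it is extendable if and only if $\Phi_{\omega_\Gamma}$ is not surjective.
\item[(ii)] Suppose that $\Gamma$ is singular. For each singular point $x$ let $\tau_x$ span the socle of the torsion of $\Omega^1_\Gamma\otimes\omega_\Gamma^2$ at $x$. Then $\Gamma$ has an extension $X$ which is nonsingular along $\Gamma$ if and only if no $\tau_x$ lies in the image of $\Phi_{\omega_\Gamma}$. Such an $X$ is normal, with $\omega_X\cong\cO_X$ and $H^1(\cO_X)=0$.
\end{enumerate}
\end{thm}

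A surface as in (ii) is either a K3 surface with at most rational double points, or a birationally ruled surface with a non-rational singular point. The second possibility cannot be excluded, even for nonsingular curves \cite{W97,ABS}. We do not claim that the constants in \eqref{H} are optimal: for $L=\omega_C$, Theorem \ref{abs} has better ones.

The proofs run as follows. The quadrics through the curve which are singular at a moving point of it form a vector bundle $\cK$. In \S\ref{S:obstr} we show that the obstructions to extending the curve vanish if every linear form on $\cK$ is constant. In \S\ref{S:comparison} we show that this property survives the creation of a node or a cusp, which reduces Theorem \ref{singular} to Theorem \ref{abs}.

The proof of Theorem \ref{main} does not use Theorem \ref{abs}. We compare the values at two points $p,q$ of a linear form on $\cK$. They agree on certain quadrics of rank at most four, attached to the pencils studied in \S\ref{S:pencils}. Theorem \ref{rankfour} says that these span all the quadrics through $C$ which are singular at both $p$ and $q$.

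The ground field is $\bC$.

\section{Conormal sheaves and obstructions}\label{S:obstr}

We use two standard facts throughout.

\begin{enumerate}
\item[(GL)] A very ample sheaf $L$ on a nonsingular curve $C$ with $\Cliff(L)<\Cliff(C)$ is normally generated (\cite{GL}, Theorem 1).
\item[(GP)] If $|L|$ is base point free and birational of dimension $r$, and $D$ is a general effective divisor of degree $\le r-1$, then $L(-D)$ is globally generated. This follows from the general position theorem (\cite{ACGH}, Ch.~III).
\end{enumerate}

Let $\Gamma\subset\bP^r$ and $L$ be as in the Introduction, and let $\nu:C\to\Gamma$ be the normalization. Put $V=H^0(L)$ and $M_L=\ker[V\otimes\cO_\Gamma\to L]$, and let $N$ be the normal bundle. The twisted conormal sequence is
\begin{equation}\label{conormal}
0\to N^\vee\otimes L\to M_L\to\Omega^1_\Gamma\otimes L\to0.
\end{equation}
After tensoring by $\omega_\Gamma$, its second map induces $\Phi_{L,\omega_\Gamma}$ on global sections.

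Let $I_2=I_2(L)=\ker[S^2V\to H^0(L^2)]$. Differentiation of quadrics along the curve defines a subbundle of $I_2\otimes\cO_C$:
$$
\cK=\ker\left[d:I_2\otimes\cO_C\longrightarrow V\otimes\nu^*L\right].
$$
Its fibre at a general point $p$ is the space $K_p=I_2(L(-p))$ of quadrics of $I_2$ singular at $p$. We say that $(\Gamma,L)$ has \emph{property} (P) if
$$
I_2^\vee\longrightarrow H^0(C,\cK^\vee)
$$
is bijective. The deformation theory in the next proof follows \cite{Pi}, \cite{W97} and \cite{CDS}.

\begin{prop}\label{criterion}
Assume that $C$ has positive genus, that $\Gamma$ is ACM, that $I_2$ generates $N^\vee(2)$, and that {\rm(P)} holds. Then $\Gamma$ has a universal extension.
\end{prop}

\begin{proof}
The kernel $\cK_\Gamma$ of $I_2\otimes\cO_\Gamma\to N^\vee(2)$ is a subbundle, and $\nu^*\cK_\Gamma=\cK$. Hence (P) gives $H^0(\cK_\Gamma^\vee)=I_2^\vee$ and $H^0(N(-2))=0$.

We also have $H^0(\cK_\Gamma^\vee(-j))=0$ for $j\ge1$. Indeed, the spaces $K_p$ have codimension $r-1$ and, by (P), they span $I_2$. So $K_{p_1}+\dots+K_{p_r}=I_2$ for general points $p_i$. Let $0\ne v\in V$ vanish at these points. If $\lambda$ is a section of $\cK_\Gamma^\vee(-j)$, then $v^j\lambda\in I_2^\vee$ vanishes on every $K_{p_i}$, so $\lambda=0$.

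Let $R=S/I$ be the homogeneous coordinate ring of $\Gamma$, where $S=\mathrm{Sym}\,V$, and let $T^1,T^2$ be its graded cotangent modules. We have
$$
T^1_{-1}=H^0(N(-1))/V^\vee,\qquad T^1_{-k}=H^0(N(-k))=0\quad(k\ge2).
$$
For a general $D=p_1+\dots+p_{r-1}$, (GP) gives the exact sequence (cf.\ \cite{La}, Lemma 1.4.1)
$$
0\to L^{-1}(D)\to M_L\to{\textstyle\bigoplus_i}\cO_\Gamma(-p_i)\to0.
$$
Thus $h^0(M_L^\vee)\le r+1$, that is, $H^0(M_L^\vee)=V^\vee$. By \eqref{conormal} and Serre duality,
\begin{equation}\label{T1}
T^1_{-1}=\coker(\Phi_{L,\omega_\Gamma})^\vee.
\end{equation}

We claim that $T^2_{-k}=0$ for $k\ge2$. Take a graded presentation
$$
0\to\Syz\to F\to I\to0,\qquad F=(I_2\otimes S(-2))\oplus F',
$$
with $F'$ free, and let $\Syz_0$ be the module of Koszul relations. By definition $T^2$ is the cokernel of $\Hom(F,R)\to\Hom(\Syz/\Syz_0,R)$. As $\Gamma$ is a local complete intersection, $\Syz/\Syz_0$ sheafifies to $\mathcal S=\ker[F\otimes\cO_\Gamma\to N^\vee]$. Since $I_2$ generates $N^\vee(2)$, there is an exact sequence
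$$
0\to\cK_\Gamma(-2)\to\mathcal S\to F'\otimes\cO_\Gamma\to0.
$$
A map $\varphi:\mathcal S\to\cO_\Gamma(-k)$ restricts to a section of $\cK_\Gamma^\vee(2-k)$. This section comes from $I_2^\vee$ if $k=2$, and is zero if $k>2$. After subtracting a map defined on $F\otimes\cO_\Gamma$, we may thus assume that $\varphi$ factors through $F'\otimes\cO_\Gamma$. So $\varphi$ extends to $F\otimes\cO_\Gamma$. Since $R=\bigoplus_j H^0(\cO_\Gamma(j))$, the claim follows.

Let $B=\mathrm{Sym}\,(T^1_{-1})^\vee$, with generators in degree one, and let $\mathfrak m$ be its irrelevant ideal. Consider a graded deformation of $R$ over $B/\mathfrak m^k$. The obstruction to lifting it to $B/\mathfrak m^{k+1}$ lies in $T^2_{-k}\otimes\mathfrak m^k/\mathfrak m^{k+1}$, and $T^1_{-k}\otimes\mathfrak m^k/\mathfrak m^{k+1}$ acts transitively on the classes of graded liftings \cite{Pi}. So the tautological deformation over $B/\mathfrak m^2$ lifts to all orders. Passing to the limit in each degree gives a flat graded $B$-algebra $\widetilde R$, a quotient of $S\otimes B$, with $\widetilde R/\mathfrak m\widetilde R=R$. Put $Y=\mathrm{Proj}\,\widetilde R$. The ring $\widetilde R$ and its restrictions to the lines $\bC e\subset T^1_{-1}$ are Cohen--Macaulay domains, because $R$ is one. Each $e\ne0$ therefore gives an extension $X_e=Y\cap\Lambda_e$.

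Conversely, let $X$ be any extension. From $0\to\cI_X(j-1)\to\cI_X(j)\to\cI_\Gamma(j)\to0$ we get $H^1(\cI_X(j))=0$ for all $j$, by ascending induction. So the coordinate ring of $X$ is a graded deformation of $R$ over $\bC[t]$. Since $T^1_{-k}=0$ for $k\ge2$, it is determined by its first order class $e\in T^1_{-1}$, up to substitutions $x_i\mapsto x_i+c_it$. Rescaling $t$ rescales $e$. The vertex of a cone cannot lie on $\bP^r$, since $\Gamma$ is not a line, so $X$ is a cone exactly when $e=0$. By \eqref{T1}, $Y$ is a universal extension.
\end{proof}

We write $Q(p,q)$ for the polar form of a quadric $Q$, evaluated on vectors representing $p$ and $q$.

\begin{lem}\label{threepoints}
Let $C$ be nonsingular of genus $g>0$, and let $\deg L\ge g+2$. Assume that $L$, $L(-p)$ and $L(-p-q)$ are very ample and normally generated for general $p,q$. Then, for general $p,q,s$,
$$
K_p+K_q=\{Q\in I_2:Q(p,q)=0\},\qquad K_p+K_q+K_s=I_2.
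$$
In particular $I_2^\vee\to H^0(\cK^\vee)$ is injective.
\end{lem}

\begin{proof}
The squares of the three sheaves are nonspecial. Passing from $L$ to $L(-p)$ lowers $\dim S^2H^0(L)$ by $r+1$ and $h^0(L^2)$ by $2$. Hence
\begin{equation}\label{codim}
\dim I_2/K_p=r-1.
\end{equation}
Likewise $K_p\cap K_q=I_2(L(-p-q))$ has codimension $r-2>0$ in $K_p$. So $K_p+K_q$ is a hyperplane of $I_2$, and $Q(p,q)$ vanishes on it. Finally $K_s\ne0$, and a nonzero $Q\in K_s$ has $Q(p,q)\ne0$ for general $p,q$.
\end{proof}

\section{A comparison result for nodes and cusps}\label{S:comparison}

Recall that the canonical sheaf of a non-hyperelliptic integral Gorenstein curve is very ample and embeds it as an ACM curve \cite{KM,Sch}.

\begin{thm}\label{comparison}
Let $\Gamma$ be an integral curve with only nodes and ordinary cusps, whose normalization $C$ has $\Cliff(C)\ge3$. Then the quadrics through the canonical model of $\Gamma$ generate $N^\vee(2)$. If $(C,\omega_C)$ has property {\rm(P)}, then so does $(\Gamma,\omega_\Gamma)$.
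\end{thm}

\begin{proof}
We argue by induction on the number of singular points, starting from Petri's theorem. For a singular point $y$, let $T_y$ be the degree two divisor over it on $C$. Fix a singular point $x$, let $\Gamma'$ be the normalization of $\Gamma$ at $x$ only, and put
$$
T=T_x,\qquad T'=\sum_{y\ne x}T_y,\qquad L'=\omega_C(T').
$$
Thus $\omega_{\Gamma'}$ and $\omega_\Gamma$ pull back to $L'$ and $L'(T)$. Let $V',I_2',\cK'$ refer to the canonical model of $\Gamma'$. Then $V=V'\oplus\bC x_0$, where $x_0$ generates $L'(T)$ along $T$, and $\Gamma'$ is the projection of $\Gamma$ from $x=(1:0:\dots:0)$.

Let $H=H^0(\omega_{\Gamma'}(-T))$, a space of dimension $r-2$. It contains $H^0(\omega_C(-T))$. The sheaf $\omega_C(-T)$ is very ample because $C$ has no $g^1_4$, and it is normally generated by (GL). By Riemann--Roch and the residue theorem, for each singular point $y\neq x$ the space $H$ also contains a form $\eta_y$ with polar divisor exactly $T_y$. In particular $H$ generates $\omega_{\Gamma'}(-T)$.

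Looking at poles along $T$, we see that every $Q\in I_2$ has the form $x_0h+q$ with $h\in H$ and $q\in S^2V'$. Every $h\in H$ occurs, because $x_0h\in H^0(\omega_{\Gamma'}^2)$ and $\Gamma'$ is ACM. This gives an exact sequence
\begin{equation}\label{IH}
0\to I_2'\to I_2\to H\to0.
\end{equation}

\emph{Step 1: $I_2$ generates the ideal of $\Gamma$ at each of its points.}
At a point other than $x$, choose $Q_0=x_0h_0+q_0\in I_2$ with $h_0$ nonzero there. By induction, $I_2'$ and $Q_0$ define locally the graph of $-q_0/h_0$ over $\Gamma'$, and this graph is $\Gamma$.

At $x$, lifts of a basis of $H$ define a nonsingular surface germ $\Sigma$ containing the germ of $\Gamma$. Its tangent plane is $\Pi=\{H=0\}$. This plane projects to the line spanned by $T$, which meets $\Gamma'$. By induction some $q'\in I_2'$ does not vanish on that line. Then $q'|_\Sigma$ has multiplicity exactly two at $x$ and vanishes on $\Gamma$. As $x$ is a double point, it is a local equation of $\Gamma$ in $\Sigma$.

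\emph{Step 2: the quotient $\cK/\cK'$.}
Let $M_H=\ker[H\otimes\cO_C\to L'(-T)]$. By \eqref{IH}, $\cK/\cK'$ is a subsheaf of $H\otimes\cO_C$. We claim that
\begin{equation}\label{sandwich}
M_H(-T)\subset\cK/\cK'\subset M_H.
\end{equation}
Let $Q$ be a section of $I_2\otimes\cO_C$ near $z\in C$, with image $h$ in $H\otimes\cO_C$. The coefficient of $x_0$ in $dQ$ is the evaluation of $h$. This gives the second inclusion. Assume now that $h$ is a section of $M_H$, so that $dQ$ is a section of $V'\otimes L'(T)$.

If $z\notin T$, Step 1 gives $dQ=dQ'+u\,dQ_0$, with $Q'$ a local section of $I_2'\otimes\cO_C$ and $u$ a function. Comparing the coefficients of $x_0$ gives $u=0$. So $Q-Q'$ is a section of $\cK$ over $h$.

If $z\in T$, let $\varepsilon$ be a local equation of $T$. Then $\varepsilon\,dQ$ is a section of $V'\otimes L'$ which is conormal to $\Gamma'$ at the general point. Since $\Gamma'$ is nonsingular at $z$, its twisted conormal bundle is a subbundle of $V'\otimes L'$ near $z$, and it is generated by $I_2'$. Hence $\varepsilon\,dQ=dQ'$ for a local section $Q'$ of $I'_2\otimes\cO_C$, and $\varepsilon Q-Q'$ is a section of $\cK$ over $\varepsilon h$. This proves \eqref{sandwich}.

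\emph{Step 3: property {\rm(P)}.}
The multiplication map
$$
H\otimes H^0(\omega_C(-T))\longrightarrow H^0(\omega_C^2(T'-2T))
$$
is surjective. Indeed, its image contains $H^0(\omega_C^2(-2T))$ by normal generation, and the products $\eta_yH^0(\omega_C(-T))$ give all polar parts along $T_y$ by very ampleness. Its dual is the first map induced on $H^1$ by
$$
0\to L'^{-1}(2T)\to H^\vee\otimes\cO_C(T)\to M_H^\vee(T)\to0.
$$
Since $h^0(\cO_C(T))=1$ and $\deg L'>4$, we get $H^0(M_H^\vee(T))=H^\vee$. By \eqref{sandwich}, $\Hom(\cK/\cK',\cO_C)=H^\vee$. So there is an exact sequence
$$
0\to H^\vee\to H^0(\cK^\vee)\to H^0(\cK'^\vee).
$$
Comparing it with the dual of \eqref{IH}, we see that (P) for $\Gamma'$ implies (P) for $\Gamma$.
\end{proof}

\section{Pencils on curves of large Clifford index}\label{S:pencils}

In this section and the next, $C$ and $c$ satisfy \eqref{H}. Since $\Cliff(C)\le\gon(C)-2$ and $\Cliff(C)\le(g-1)/2$, we have
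$$
\gon(C)\ge c+8,\qquad g\ge4c+21.
$$
We use the notation $C_b$, $C^r_b$, $W^r_b$ and the basic results of \cite{ACGH}, Ch.~IV. Put
$$
a=g-c-3,\qquad m=c+2=g-a-1,\qquad\rho=2a-g-2=a-c-5,
$$
and let $Z=C^1_a\subset C_a$ be the scheme of divisors of degree $a$ which move. These pencils play a role similar to that of the pencils of degree $g-2$ in \cite{Vo} and \cite{ABS}. We begin with an estimate of Martens--Mumford type.

\begin{lem}\label{martens}
For $b\le a$, let $P_b$ be the set of globally generated $A\in\mathrm{Pic}^b(C)$ with $h^0(A)=2$ and $h^1(A^2)>0$. Then $\dim P_b\le b-c-7$.
\end{lem}

\begin{proof}
Let $A$ be general in a component of $P_b$ of dimension $w$. By the base point free pencil trick,
$$
w\le\dim T_AW^1_b=2b-g-2+h^1(A^2)=h^0(A^2)-3.
$$
Suppose that $h^1(A^2)=1$. Then $w\le2b-g-1$, which suffices if $b\le g-c-6$. If $b\ge g-c-5$, we use that $A\mapsto\omega_CA^{-2}$ has finite fibres and effective values:
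$$
w\le2g-2-2b\le2c+8\le b-c-7.
$$

Suppose that $h^1(A^2)\ge2$. Then $\Cliff(C)\le2b-2(w+2)$, which suffices in the first case of \eqref{H}. In the second case, assume that $w\ge b-c-6$. Martens' theorem (\cite{ACGH}, IV.5.1), applied to $A^2$ or to its residual, gives $w\le2b-2(w+2)-1$. Hence $b\le3c+13$ and $g>(b-1)^2$.

The rational functions defining the pencils of our component generate the function field of a curve $C'$. Let $n$ be the degree of $C\to C'$, and adjoin these functions one at a time. By the Castelnuovo--Severi inequality, a step of degree $k$ multiplies the number $(\text{genus})+b-1$ by at most $k$. If $n=1$ this gives $g+b-1\le b(b-1)$, which is false. So $n\ge2$, and $\dim W^1_{b/n}(C')\ge w$. By \cite{FHL}, if $\dim W^1_d\ge2$ then $W^1_{d-1}$ is nonempty of dimension $\ge\dim W^1_d-2$. Therefore
$$
\gon(C)\le n\,\gon(C')\le b-n\lfloor w/2\rfloor\le b-w+1\le c+7,
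$$
a contradiction.
\end{proof}

\begin{prop}\label{integral}
The scheme $Z$ is integral, of the expected dimension $\rho+1$. A general $D\in Z$ is reduced and $|D|$ is a base point free pencil. Moreover $\dim W^1_b\le b-c-7$ for $b\le g-c-5$.
\end{prop}

\begin{proof}
Let $b\le a$. Every component of $C^1_b$ has dimension $\ge2b-g-1$. The general point of a component of $C^1_b$ or $W^1_b$ has $h^0=2$ (\cite{ACGH}, IV.1.7 and IV.3.5). Consider the divisors $D\in C_b$ with $h^0(D)=2$ and $j$ base points, and let $A$ be the moving part.
\begin{itemize}
\item Those with $A\notin P_{b-j}$ form a family of dimension $\le2b-g-1-j$. Their Petri map is injective, so they are nonsingular points of $C^1_b$.
\item Those with $A\in P_{b-j}$ form a family of dimension $\le b-c-6$, by Lemma \ref{martens}.
\end{itemize}
This gives the bound on $\dim W^1_b$, and also $\dim C^1_{a-1}\le\rho-1$. For $b=a$ it shows that $Z$ has pure dimension $\rho+1$, with general points as stated. Being determinantal of the expected dimension, $Z$ is Cohen--Macaulay. Its singular points outside $C^2_a$ form a set of dimension $\le\rho-1$.

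A general member $D$ of a component of $C^2_a$ has $h^0(D)=3$ and contains a point $z$ with $h^0(D-z)=2$. Then $z$ is one of the finitely many base points of $|\omega_C(z-D)|$. So $\dim C^2_a\le\dim C^1_{a-1}\le\rho-1$. Thus $Z$ is normal. It is connected, because $W^1_a$ is connected when $\rho\ge1$ \cite{FL}.
\end{proof}

For an invertible sheaf $F$ on $C$, let $F^{[a]}$ be the bundle on $C_a$ with fibres $H^0(F|_D)$. Let $\cN_F=\det F^{[a]}$, and let $F^{(a)}$ be the invariant descent of $F^{\boxtimes a}$ to $C_a$. The tangent bundle of $C_a$ is $\Theta=(\omega_C^{[a]})^\vee$, and one has the standard identities
$$
H^0(\cN_F)={\textstyle\bigwedge^a}H^0(F),\qquad\cN_F\otimes\det\Theta=(F\omega_C^{-1})^{(a)}.
$$
The scheme $Z$ is the degeneracy locus of the middle map in
\begin{equation}\label{ev}
0\to\mathcal M\to H^0(\omega_C)\otimes\cO_{C_a}\to\omega_C^{[a]}\to\mathcal C\to0.
\end{equation}
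Let $G=[\Theta\to H^1(\cO_C)\otimes\cO_{C_a}]$ be the dual map, seen as a complex in degrees $0,1$. The $k$-th symmetric power of a complex $[E^0\to E^1]$ of bundles has terms $S^{k-j}E^0\otimes\bigwedge^jE^1$. In characteristic zero it is the invariant part of the $k$-th tensor power, so it respects quasi-isomorphisms.

Since $Z$ has the expected codimension, the Eagon--Northcott and Buchsbaum--Rim complexes are exact (\cite{Ei}, A2.6). In our notation this gives
\begin{equation}\label{BR}
\cI_Z\simeq S^{m+1}G\otimes\det\Theta\,[m+1],\qquad\mathcal M\simeq S^mG\otimes\det\Theta\,[m].
\end{equation}
It also shows that $\mathcal C$ is a Cohen--Macaulay sheaf, hence torsion free on $Z$. The use of the Buchsbaum--Rim complex on symmetric products, under a condition on $\dim W^1_b$, follows an idea of Agostini \cite{Ag}.

\begin{lem}\label{vanishing}
Let $F$ be an invertible sheaf on $C$ and let $1\le k\le m+1$.
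\begin{enumerate}
\item[(i)] If $h^0(F(\xi))=0$ for all $\xi\in C_k$, then $\bH^j(S^kG\otimes F^{(a)})=0$ for $j\le k+1$.
\item[(ii)] If $F=\cO_C(x+y-T)$, with $T\in C_k$ and $x,y\notin T$, then $\bH^{k+1}(S^kG\otimes F^{(a)})$ has dimension at most $g-2-k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal D_i\subset C\times C_i$ be the universal divisor and $\pi$ the projection to $C_i$. Put $E=R\pi_*\cO(\mathcal D_a)$ on $C_a$, and $F_i=R\pi_*(F(\mathcal D_i))$ on $C_i$. The restriction sequence of $\mathcal D_a$ shows that $G$ is the cone of the canonical section $\cO\to E$. Represent $E$ by a complex of bundles $[E^0\to E^1]$ with $\cO\subset E^0$ a subbundle. We obtain an exact triangle
\begin{equation}\label{triangle}
S^{k-1}E\to S^kE\to S^kG.
\end{equation}
By the K\"unneth formula,
\begin{equation}\label{reciprocity}
\bH^j(C_a,S^iE\otimes F^{(a)})=\bH^j(C_i,S^aF_i).
\end{equation}
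Indeed, both sides are the $\mathfrak S_i\times\mathfrak S_a$-invariant part of $H^j(C^i\times C^a,F^{\boxtimes a}(\sum\Delta_{uv}))$, where $\Delta_{uv}$ equates the $u$-th coordinate of $C^i$ with the $v$-th coordinate of $C^a$.

Over the open set where $h^0(F(\xi))=0$, the complex $F_i$ is quasi-isomorphic to a bundle in degree $1$, and so $S^aF_i$ to a bundle in degree $a$. In case (i), the groups \eqref{reciprocity} therefore vanish for $i=k-1,k$ and $j<a$. As $k+2<a$, (i) follows from \eqref{triangle}.

In case (ii), suppose that $\deg\xi\le k$ and that $F(\xi)$ has a section. The divisor $x+y+\xi$ has degree less than $\gon(C)$, so it contains $T$, and $\xi=T$. Hence \eqref{reciprocity} still vanishes for $i=k-1$ and $j<a$. It remains to compute $\bH^{k+1}(C_k,S^aF_k)$.

Near $T$ the complex $F_k$ is represented by a map $\cO\to\cO^{g-2}$ vanishing at $T$. The differential of this map is the composition
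$$
H^0(\cO_T(T))\to H^1(\cO_C)\to H^1(\cO_C(x+y)),
$$
which is injective because $h^0(T+x+y)=1$. In a suitable basis the map is thus $(z_1,\dots,z_k,0,\dots,0)$, where the $z_i$ are local coordinates. So $S^aF_k$ is the Koszul complex of this sequence, cut off in degree $a$. Its cohomology sheaves in degrees $<a$ are supported at the point $T$, and the one in degree $k+1$ has length $g-2-k$. This proves (ii).
\end{proof}

If $L$ is very ample and $\Cliff(L)<\Cliff(C)$, then $h^1(L)\le1$. So either $L$ is nonspecial of degree $2g-\Cliff(L)$, or $L=\omega_C(-T)$ with $T$ effective of degree $\Cliff(L)$.

\begin{prop}\label{web}
Let $L$ be very ample with $\Cliff(L)=c+e$, where $e\in\{0,2\}$, and let $D\in Z$ be general. Then $h^0(L(-D))=4-e$. If $e=0$, then $I_2(L(-D))=0$.
\end{prop}

\begin{proof}
If $L$ is nonspecial then $\chi(L(-D))=4-e$. If $L=\omega_C(-T)$ then
$$
h^0(L(-D))\ge h^0(\omega_C(-D))-\deg T=4-e.
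$$
For the opposite inequality, take a general effective divisor $J$ of degree $4-e$ and general points $x,y$. Put $L_0=L(-J)$ if $L$ is nonspecial, and $L_0=L(x+y-J)$ otherwise. Then $\deg L_0=g-1+a$, and $h^1(L_0(-z))=0$ for every $z\in C$. In the first case this follows from (GP). In the second it holds because $T+J+z$ has degree $c+5<\gon(C)$ and does not contain $x+y$.

In particular $h^0(L_0)=a$. The determinant of $H^0(L_0)\otimes\cO\to L_0^{[a]}$ is a nonzero section of $\cN_{L_0}$, which vanishes exactly where $h^0(L_0(-D))>0$.

The sheaf $F=L_0\omega_C^{-1}$ has degree $-m$. If $F(\xi)\cong\cO_C(z)$ for some $\xi\in C_{m+1}$, then $h^1(L_0(-z))>0$, which we have excluded. So \eqref{BR} and Lemma \ref{vanishing}(i) give $H^0(\cI_Z\otimes\cN_{L_0})=0$. Hence $h^0(L_0(-D))=0$ for general $D\in Z$, and $h^0(L(-D))\le4-e$.

Let $e=0$. A nonzero element of $I_2(L(-D))$ has rank $3$ or $4$, so it gives a decomposition $L(-D)=B_1\otimes B_2$ with $h^0(B_i)\ge2$. We have $\deg B_1+\deg B_2\le g+3$, and so $\deg B_i\le g+3-\gon(C)\le g-c-5$. By Proposition \ref{integral}, such products depend on at most $g+3-2(c+7)=\rho-3$ parameters. But $L(-D)$ depends on $\rho$ parameters.
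\end{proof}

\section{Quadrics of rank four}\label{S:rankfour}

Let $D\in Z$ be general and let $f\in H^0(\cO_C(D))$ be nonconstant. Two sections $t,t'\in H^0(L(-D))\subset H^0(L)$ give a quadric of rank at most four:
$$
Q_D(t\wedge t')=t\cdot(ft')-t'\cdot(ft)\in I_2(L).
$$
When $h^0(L(-D))=2$ we take $t,t'$ to be a basis and write simply $Q_D$. The next result is the analogue of Green's theorem on canonical curves \cite{Gr}.

\begin{thm}\label{rankfour}
Let $L$ be very ample with $\Cliff(L)=c+2$. Then the quadrics $Q_D$, for general $D\in Z$, span $I_2(L)$.
\end{thm}

\begin{proof}
By Proposition \ref{web} the quadrics $Q_D$ are defined. Since $Z$ is irreducible, their span does not change when $D$ is restricted to a smaller dense open set.

Put $L^+=L$ if $L$ is nonspecial. If $L=\omega_C(-T)$, put $L^+=L(x+y)$ with $x,y$ general. In both cases $L^+$ is nonspecial, globally generated and birational, and $W=H^0(L^+)$ has dimension $a+2$. For general $D\in Z$ we have $H^0(L^+(-D))=H^0(L(-D))$. In the special case this holds because $h^1(L(-D))=2$ and $x,y$ are general.

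Let $\mathcal A\subset I_2(L^+)^\vee$ be the annihilator of the quadrics $Q_D$. Write $M=M_{L^+}$ and $\cN=\cN_{L^+}$. We shall embed $\mathcal A$ in $H^1(\mathcal M\otimes\cN)$.

\emph{Step 1: a residue formula.}
Consider the Koszul sequence
\begin{equation}\label{koszul}
0\to{\textstyle\bigwedge^2}M\to{\textstyle\bigwedge^2}W\otimes\cO_C\to M\otimes L^+\to0.
\end{equation}
Since $H^0(M\otimes L^+)=I_2(L^+)\oplus\bigwedge^2W$, its coboundary identifies $I_2(L^+)$ with the kernel of $H^1(\bigwedge^2M)\to\bigwedge^2W\otimes H^1(\cO_C)$. By duality,
\begin{equation}\label{gamma}
I_2(L^+)^\vee=H^0({\textstyle\bigwedge^2}M^\vee\otimes\omega_C)\big/\big({\textstyle\bigwedge^2}W^\vee\otimes H^0(\omega_C)\big).
\end{equation}
Let $\gamma$ represent $\mu\in I_2(L^+)^\vee$. For any $D\in C_a$, sections $t,t'\in H^0(L^+(-D))$ define sections of $M|_D$, so that $\gamma(t\wedge t')\in H^0(\omega_C|_D)$ makes sense.

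Let $D\in Z$ be general. The meromorphic section $f\,t\wedge t'$ of $\bigwedge^2W\otimes\cO_C$ maps in \eqref{koszul} to the regular section $t\otimes ft'-t'\otimes ft$, whose image in $S^2W$ is $Q_D$. The coboundary of this section is therefore represented by the polar part of $f\,t\wedge t'$. Up to a sign independent of $D$, we get
\begin{equation}\label{residue}
\mu(Q_D)=\sum_{z\in D}\mathrm{Res}_z\big(f\,\gamma(t\wedge t')\big).
\end{equation}

\emph{Step 2: passage to $C_a$.}
The locus of $D\in C_a$ with $h^0(L^+(-D))>2$ has codimension $\ge2$. Otherwise its preimage in $C^a$ would dominate $C^{a-1}$ under some projection, and $L^+(-D_0)$ would have a base point for general $D_0\in C_{a-1}$, against (GP).

Outside this locus the spaces $H^0(L^+(-D))$ form a rank two bundle with determinant $\cN^{-1}$. So $t\wedge t'\mapsto\gamma(t\wedge t')$ extends to a section
$$
\hat\gamma\in H^0(C_a,\omega_C^{[a]}\otimes\cN).
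$$
The map $\gamma\mapsto\hat\gamma$ is injective. Indeed, $a+2$ general points give a basis of $W^\vee$. If $z$ is one of them, the elements $t\wedge t'$ attached to the subsets $D\ni z$ with $a$ elements span the fibre of $\bigwedge^2M$ at $z$.

Since $H^0(\cN)=\bigwedge^aW\cong\bigwedge^2W^\vee$, the denominator of \eqref{gamma} is mapped onto the image of $H^0(\omega_C)\otimes H^0(\cN)$. Thus $\mu=0$ if and only if $\hat\gamma$ lies in that image.

Now let $\mu\in\mathcal A$. The fibre of $\mathcal C$ at a general $D\in Z$ is $H^0(\omega_C|_D)/H^0(\omega_C)$, which is dual to $\bC f$ under the residue pairing. By \eqref{residue}, the image of $\hat\gamma$ in $\mathcal C\otimes\cN$ vanishes at the general point of $Z$. It is then zero, because $\mathcal C$ is torsion free on $Z$. By \eqref{ev}, the obstruction to lifting $\hat\gamma$ to $H^0(\omega_C)\otimes H^0(\cN)$ gives a linear injection
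$$
\mathcal A\hookrightarrow H^1(\mathcal M\otimes\cN)=\bH^{m+1}(S^mG\otimes F^{(a)}),\qquad F=L^+\omega_C^{-1}.
$$

\emph{Step 3: conclusion.}
Suppose that $L$ is nonspecial. For $\xi\in C_m$ the sheaf $F(\xi)$ has degree $2$. If it were $\cO_C(J)$ with $J$ effective, we would have $h^1(L(-J))>0$, contrary to very ampleness. So $\mathcal A=0$ by Lemma \ref{vanishing}(i).

Suppose that $L=\omega_C(-T)$. Then $\deg T=m$, and Lemma \ref{vanishing}(ii) gives $\dim\mathcal A\le g-2-m=a-1$. Write $W=H^0(L)\oplus\bC x_0$. For $h\in H^0(L(-x-y))$, the product $x_0h$ lies in $H^0(L^2)$, which is a quotient of $S^2H^0(L)$ by (GL). Hence
$$
\dim I_2(L^+)/I_2(L)\ge h^0(L(-x-y))=a-1.
$$
The span of the $Q_D$ is contained in $I_2(L)$ and has codimension $\le a-1$ in $I_2(L^+)$. So it equals $I_2(L)$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{singular}}

\begin{proof}[Proof of Theorem \ref{main}]
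We first show that every very ample $L$ with $\Cliff(L)\le c$ has property (P). We write $K_{pq}=K_p\cap K_q$.

\emph{Step 1: if $L$ is very ample and $\Cliff(L)\le c+2$, then $L(-p)$ is very ample for general $p$.}
For $L=\omega_C(-T)$ this follows from $\deg T+3<\gon(C)$. For nonspecial $L$ it is enough to show that at most one $J\in C_3$ has $h^1(L(-J))>0$. For such a $J$, the system $|\omega_CL^{-1}(J)|$ contains a divisor $R_J$ of degree $\Cliff(L)+1$. It is disjoint from $J$, because $L$ is very ample. Given two such divisors $J,J'$, we have $J+R_{J'}\sim J'+R_J$, in degree $\le c+6<\gon(C)$. So the two sides are equal, and $J=J'$.

Subtracting a general point raises $\Cliff(L)$ by one. Hence, by (GL), Lemma \ref{threepoints} applies to every very ample sheaf of Clifford index $\le c+1$.

\emph{Step 2: if $\Cliff(L)\le c$ and $\lambda\in H^0(\cK^\vee)$, then for general $p,q$ the values $\lambda_p\in K_p^\vee$ and $\lambda_q\in K_q^\vee$ agree on $K_{pq}$.}

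Suppose first that $\Cliff(L)=c$. Fix general $p,q$, so that $L(-p-q)$ is very ample, and then take a general $D\in Z$. By Proposition \ref{web}, the space $U=H^0(L(-D))$ has dimension $4$, and $H^0(L(-D-p-q))$ has a basis $t,t'$. In particular $p,q$ are not base points of $L(-D)$.

Let $B$ be the moving part of $L(-D)$. The bundle $M_B$ has rank $3$, so $\bigwedge^2M_B^\vee\cong M_B\otimes B$. As $I_2(B)=0$, this bundle has a $6$-dimensional space of sections. The restriction map
$$
{\textstyle\bigwedge^2}U^\vee\longrightarrow H^0({\textstyle\bigwedge^2}M_B^\vee)
$$
is injective: a form in its kernel is divisible by the evaluation at every point of $C$, and these evaluations span $U^\vee$. It is therefore bijective.

The linear map $Q_D:\bigwedge^2U\to I_2$ sends the subbundle $\bigwedge^2M_B$ into $\cK$. Indeed, if two elements of $U$ vanish at a general point, then so do the four linear forms occurring in their quadric. The pullback of $\lambda$ to $\bigwedge^2M_B$ is thus a constant form $\alpha\in\bigwedge^2U^\vee$. The element $t\wedge t'$ lies in the fibres of $\bigwedge^2M_B$ at both $p$ and $q$, so
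$$
\lambda_p(Q_D(t\wedge t'))=\alpha(t\wedge t')=\lambda_q(Q_D(t\wedge t')).
$$
By Theorem \ref{rankfour}, these quadrics span $I_2(L(-p-q))=K_{pq}$ as $D$ varies.

If $\Cliff(L)<c$, we use descending induction on $\Cliff(L)$. The bundle $\cK$ of $L(-s)$ is contained in that of $L$. So the statement for $L(-s)$ shows that $\lambda_p=\lambda_q$ on $K_{pq}\cap K_s$, for general $p,q,s$. These subspaces span $K_{pq}$, by Lemma \ref{threepoints} applied to $L(-p-q)$.

\emph{Step 3: property {\rm(P)}.}
Injectivity holds by Lemma \ref{threepoints}. Let $\lambda\in H^0(\cK^\vee)$ and fix general $p,q,s$. By Step 2, $\lambda_p$ and $\lambda_q$ define a linear form on $K_p+K_q$. Lemma \ref{threepoints}, applied to $L$ and to $L(-s)$, gives
$$
(K_p+K_q)\cap K_s=\{Q\in K_s:Q(p,q)=0\}=K_{ps}+K_{qs}.
$$
On this space our form agrees with $\lambda_s$, by Step 2. So there is a linear form $\mu$ on $I_2=K_p+K_q+K_s$ which extends $\lambda_p,\lambda_q,\lambda_s$. For general $u$, Lemma \ref{threepoints} applied to $L(-u)$ gives $K_u=K_{up}+K_{uq}+K_{us}$. By Step 2 again, $\lambda_u=\mu|_{K_u}$. Thus $\lambda$ is the image of $\mu$.

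\emph{Step 4: conclusion.}
Let $L$ be as in the theorem. The curve is ACM by (GL). Since it has no trisecant lines, $L(-p)$ is very ample for every $p$, and hence normally generated. So \eqref{codim} holds at every point of $C$, which means that $I_2$ generates $N^\vee(2)$. Proposition \ref{criterion} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{singular}]
(i) Consider the canonical model of the normalization $C$. By Theorem \ref{abs}, the cubics through it surject onto $H^0(N^\vee(3))$. By Petri's theorem,
$$
I_2\otimes H^0(\omega_C)\longrightarrow H^0(N^\vee(2)\otimes\omega_C)
$$
is then surjective. Dually, $H^1(N(-2))\to I_2^\vee\otimes H^1(\cO_C)$ is injective. The sequence
$$
0\to N(-2)\to I_2^\vee\otimes\cO_C\to\cK^\vee\to0
$$
shows that $I_2^\vee\to H^0(\cK^\vee)$ is surjective. It is injective by (GL) and Lemma \ref{threepoints}. So $(C,\omega_C)$ has property (P), and (i) follows from Theorem \ref{comparison} and Proposition \ref{criterion}.

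(ii) By \eqref{T1} and Serre duality, $T^1_{-1}$ is the annihilator of the image of $\Phi_{\omega_\Gamma}$ in
$$
H^0(\Omega^1_\Gamma\otimes\omega_\Gamma^2)^\vee=\Ext^1(\Omega^1_\Gamma,\omega_\Gamma^{-1}).
$$
Let $\phi(u,v)=0$ be a local equation of $\Gamma$ at a singular point $x$. By local duality, the torsion of $\Omega^1_\Gamma\otimes\omega^2_\Gamma$ at $x$ is dual to $T^1_x=\bC[[u,v]]/(\phi,\phi_u,\phi_v)$. Restricting a linear form to this torsion corresponds to the localization map $\Ext^1\to T^1_x$, and $\tau_x$ spans the annihilator of the maximal ideal of $T^1_x$.

Near $x$, the extension with class $e\in T^1_{-1}$ has an equation $\phi+t\psi=0$, where $\psi|_{t=0}$ represents the image of $e$ in $T^1_x$. It is nonsingular at $x$ if and only if $\psi$ is a unit, that is, if and only if $e(\tau_x)\ne0$. By (i), every $e$ comes from an extension. There is an $e$ with $e(\tau_x)\ne0$ for all $x$ if and only if no $\tau_x$ lies in the image of $\Phi_{\omega_\Gamma}$. This proves the equivalence.

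Finally, let $X$ be an extension which is nonsingular along the ample divisor $\Gamma$. Then $X$ has finitely many singular points. It is ACM, so it is normal and $H^1(\cO_X)=0$. The coordinate ring $R$ of $\Gamma$ has canonical module $R(1)$, and therefore $\omega_X\cong\cO_X$.
\end{proof}

\end{document}
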